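# Steady Boltzmann flow past a cylinder: the Stokes paradox and Lamb's drag law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the steady hard-sphere Boltzmann equation outside a plane obstacle, with a uniform stream of speed $U$ at infinity. Ukai and Asano solved the corresponding problem for small $U$ in dimension at least three. In the plane, an expansion in powers of $U$ is ruled out by the Stokes paradox. We prove that, at every Knudsen number and for all small $U>0$, the plane problem has a nonnegative, locally unique solution. The obstacle may be any Lipschitz body with accommodation coefficient bounded below, or any convex body with arbitrary accommodation, including specular reflection. The far field is Oseen's wake, and the drag obeys Lamb's law $4\pi\eta U/\log(1/U)$, where $\eta$ is the viscosity. The proof combines an $L^2$–$L^\infty$ estimate based on two Maxwellians with a logarithmic gain for the force on the obstacle.

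**Contents.** 1. Introduction. 2. Reformulation and boundary conditions. 3. Estimates on the linear problem in the whole plane. 4. Existence for the linear exterior problem. 5. Construction of the flow and remainder estimate. 6. Appendix.

## 1. Introduction

### 1.1. Background

Flow past a body at rest is one of the basic boundary value problems of kinetic theory. In 1983, Ukai and Asano [16] constructed steady solutions for a slow stream past a convex body in dimension at least three, and they proved stability in [17]. Steady problems in unbounded domains were studied in the same period by Maslova [14, 15]. Esposito, Guo and Marra [4] treated three-dimensional bodies that need not be convex, with diffuse reflection, in the limit of small Knudsen and Mach numbers.

The plane problem, which describes flow past an infinite cylinder, is different. Stokes found that the linearized equations of a viscous fluid have no solution that vanishes on a cylinder and tends to a nonzero constant. Lamb [13] used Oseen's equations to derive a drag law containing the logarithm of the speed. For the Navier–Stokes equations, the paradox was resolved rigorously by Finn and Smith [5].

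Cercignani [2] showed that the paradox persists for the linearized Boltzmann equation, and Yamamoto and Sera [18] computed the flow for the BGK model by formal matching. To our knowledge, no existence theorem has been proved for the nonlinear Boltzmann equation in this setting. We prove one here and justify Lamb's law.

Let $\mathcal O\subset\mathbb R^2$ be the closure of a nonempty bounded Lipschitz open set, and assume that $\Omega=\mathbb R^2\setminus\mathcal O$ is connected. The unit of length is the mean free path. The size of $\mathcal O$ is arbitrary, so every Knudsen number is allowed. Velocities belong to $\mathbb R^3$; we write $\bar v=(v_1,v_2)$ and identify $\mathbb R^2$ with $\mathbb R^2\times\{0\}$. The equation is
$$v\cdot\nabla_xF=Q(F,F)\quad\text{in }\Omega\times\mathbb R^3, \tag{1.1}$$
where $Q(F,G)=Q^+(F,G)-F\,\nu[G]$ and
$$Q^+(F,G)=\int_{\mathbb R^3}\int_{\mathbb S^2}|v-u|F(v')G(u')\frac{d\sigma}{4\pi}\,du,\qquad \nu[G]=\int_{\mathbb R^3}|v-u|G(u)\,du .$$
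Here $v',u'=\frac{v+u}2\pm\frac{|v-u|}2\sigma$, so $Q^+$ is symmetric. At infinity we prescribe
$$F\to M:=(2\pi)^{-3/2}e^{-|\xi|^2/2},\qquad \xi=v-Ue_1 . \tag{1.2}$$
We write $M_0$ for the same Maxwellian with $U=0$.

Let $\vec n$ be the unit normal pointing into $\Omega$. Put $\gamma=\partial\mathcal O\times\mathbb R^3$ and $\gamma_\pm=\gamma\cap\{\mp v\cdot\vec n>0\}$. We impose Maxwell's condition
$$F|_{\gamma_-}=\mathcal BF:=(1-\alpha(x))F(x,R_xv)+\alpha(x)\sqrt{2\pi}\,M_0(v)\int_{u\cdot\vec n<0}F(x,u)|u\cdot\vec n|\,du, \tag{1.3}$$
where $R_xv=v-2(v\cdot\vec n)\vec n$ and $\alpha:\partial\mathcal O\to[0,1]$ is measurable. Throughout the paper we assume that
$$\operatorname{ess\,inf}\alpha>0\qquad\text{or}\qquad\mathcal O\text{ is convex}. \tag{1.4}$$
A solution is a function that is absolutely continuous and satisfies the equation on almost every characteristic segment in $\Omega$. Its boundary values are its limits along these segments.

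### 1.2. Formal Stokes–Oseen expansion

Let $0<U\le\frac12$ and $\ell=\log(1/U)$. Write $F=M+g$, and set $r[\phi]=\mathcal B\phi-\phi|_{\gamma_-}$. Then
$$v\cdot\nabla_xg+Lg=Q(g,g),\qquad g|_{\gamma_-}=\mathcal Bg+r[M], \tag{1.5}$$
where $Lg=-Q(M,g)-Q(g,M)$. The operator $L$ acts in $H=L^2(\mathbb R^3;M^{-1}dv)$, and the viscosity
$$\eta=\big\langle L^{-1}(\xi_1\xi_2M),\,\xi_1\xi_2M\big\rangle_H>0$$
does not depend on $U$. The force on the obstacle, per unit length of the cylinder, is
$$\mathbf D[F]=-\int_\gamma\bar v\,(v\cdot\vec n)F\,dS\,dv .$$

Seen from far away, the obstacle is a point force. One therefore expects the bulk velocity to be $Ue_1-\mathsf E_U\mathbf D[F]$, where $\mathsf E_U$ is Oseen's tensor:
$$\widehat{\mathsf E}_U(k)=\frac{I-k\otimes k/|k|^2}{iUk_1+\eta|k|^2}.$$
For $|x|\sim1$ we have $\mathsf E_U(x)=\frac{\ell}{4\pi\eta}I+O(1)$, which has no limit as $U\to0$. This is the paradox. If the gas is to be nearly at rest near the body, the force should be close to
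$$\mathbf D_*=\frac{4\pi\eta U}{\ell}\,e_1 .$$

To justify this picture we need uniform estimates for the linear problem
$$v\cdot\nabla_xg+Lg=0\ \text{ in }\Omega,\qquad g|_{\gamma_-}=\mathcal Bg+r,\qquad g=0\ \text{ in }\mathcal O. \tag{1.6}$$
Define the weights
$$\omega_0=e^{-3|v|^2/8},\qquad\lambda=(\langle v\rangle/|\bar v|)^{1/4}\ge1,\qquad\omega=\lambda\omega_0 .$$
They are invariant under $R_x$, and $\langle v\rangle^j\omega\in H$ for all $j$. For a space $E$ of functions on $\mathbb R^2$, put
$$\|g\|_{X(E)}=\operatorname*{ess\,sup}_v\ \omega(v)^{-1}\|g(\cdot,v)\|_E,\qquad X^p=X(L^p),\qquad X^{p,\infty}=X(L^{p,\infty}).$$
On the boundary, put $|r|_\gamma=\|r/\omega\|_{L^\infty(\gamma_-)}$. If $\alpha=0$ almost everywhere, we call $r$ *admissible* when
$$\int_{\gamma_-}(1,v_3,|v|^2)\,(v\cdot\vec n)\,r\,dS\,dv=0 .$$
Otherwise every $r$ is admissible.

**Theorem 1.1.** *There are $U_0,C>0$, depending only on $\mathcal O$ and $\alpha$, with the following property. If $0<U\le U_0$ and $|r|_\gamma<\infty$, then (1.6) has a unique solution $g=\mathcal Sr$ in $X^\infty\cap X^{3,\infty}$. If $r$ is admissible, then*
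$$\|g\|_{X^\infty}+U^{2/3}\ell\,\|g\|_{X^{3,\infty}}+\ell\,|\mathbf D[g]|\le C|r|_\gamma . \tag{1.7}$$

**Remark 1.2.** The factors $\ell$ in (1.7) are what make the nonlinear problem perturbative. Admissibility reflects the fact that a specular wall exchanges neither heat nor axial momentum with the gas.

### 1.3. Main result

**Theorem 1.3.** *There are $U_1,C,c>0$, depending only on $\mathcal O$ and $\alpha$, such that for $0<U\le U_1$ the problem (1.1)–(1.3) has a solution $F\ge0$ with*
$$|F-M|\le CU\omega_0,\qquad\|F(\cdot,v)-M(v)\|_{L^{3,\infty}(\Omega)}\le CU^{1/3}\ell^{-1}\omega_0(v). \tag{1.8}$$
*It is the only solution satisfying (1.8) with the larger right-hand sides $cU\ell\,\omega_0$ and $cU^{1/3}\omega_0$. Moreover,*
$$\Big|\mathbf D[F]-\frac{4\pi\eta U}{\ell}e_1\Big|\le\frac{CU}{\ell^2}, \tag{1.9}$$
$$\int_{\mathbb R^3}|F(x,v)-M_0(v)|\,dv\le\frac{CU}{\ell}\log(e+|x|)\quad\text{for a.e. }x\in\Omega, \tag{1.10}$$
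$$\Big\|\int_{\mathbb R^3}\bar vF\,dv-Ue_1+\mathsf E_U\mathbf D[F]\Big\|_{L^{3,\infty}(\Omega)}\le\frac{CU^{1/3}}{\ell^2}. \tag{1.11}$$

**Remark 1.4.** The condition (1.2) is attained in the sense of (1.8). Since $\mathsf E_U(x)=\mathsf E_1(Ux)$, the wake $\mathsf E_U\mathbf D[F]$ has norm of exact order $U^{1/3}/\ell$ in $L^{3,\infty}$. Thus (1.11) identifies the leading term, and the second bound in (1.8) is sharp. By (1.9), the leading term of the drag does not depend on the shape or size of the body, or on $\alpha$.

**Remark 1.5.** The constant $U_1$ comes from a compactness argument and is not explicit. We do not treat dynamical stability, or nonconvex obstacles with $\operatorname{ess\,inf}\alpha=0$.

### 1.4. Key points of the proof

**1.4.1. Two Maxwellians.** Collisions dissipate the norm of $L^2(M^{-1})$, while the wall dissipates the norm of $L^2(M_0^{-1})$. The energy identity therefore contains
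$$\int_\gamma(v\cdot\vec n)\,g^2\,(M^{-1}-M_0^{-1})\,dS\,dv .$$
This term has no sign and carries an unbounded weight, so an $L^2$ estimate cannot absorb it.

Huang, Ouyang and Wang [10] met a similar conflict between a drifting Maxwellian and a curved wall, in the Knudsen layer of a disk. Their idea is our starting point. One bounds the bad term by a small factor times the square of a sup norm, weighted by a Gaussian at rest, and one recovers the sup norm through $L^\infty_xL^2_v$. Their small factor is the curvature of the layer; ours is $U$. The $L^2$–$L^\infty$ method is due to Guo [8], and the use of a second Maxwellian goes back to [1, 9].

**1.4.2. The logarithmic gain.** In an exterior domain, the energy identity gives no bound on the fluid part of $g$. We extend $g$ by zero and regard the obstacle as a localized source in the whole plane. Near the source, the solution equals $\ell$ times its total force and heat flux, up to a bounded error. Since $g$ vanishes in $\mathcal O$, these fluxes must be $O(1/\ell)$.

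**1.4.3. Compactness.** Following the change of variables in [10], we work on one free flight at a time and use only the invariance of the particle flux. In the plane, this bounds integrals of velocity averages over arbitrary segments. No Jacobian of a reflected trajectory is needed.

**1.4.4. The nonlinear term.** The wake belongs to $L^{3,\infty}$, and the quadratic term is critical in this space. At the size $U^{1/3}$ it would be as large as the linear terms. The factor $1/\ell$ in (1.7) gives a contraction. Weak Lebesgue spaces were used for exterior Navier–Stokes flows in [12].

Section 2 reduces (1.6) to an equation in the whole plane, which is studied in Section 3. Theorem 1.1 is proved in Section 4 and Theorem 1.3 in Section 5. Section 6 contains the collision estimates.

**Notations.** Constants $C,c>0$ may depend on $\mathcal O$ and $\alpha$, but not on $U$. We write $\langle v\rangle=(1+|v|^2)^{1/2}$, and $\langle\cdot,\cdot\rangle$ is the inner product of the complexified space $H$. The orthogonal projection onto $\mathcal N=\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}M$ is $\mathbf P$. We fix an open ball $B_{R_0}\supset\mathcal O$ centered at the origin, and set $\hat f(k)=\int e^{-ik\cdot x}f\,dx$.

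For $p>1$, the space $L^{p,\infty}$ carries an equivalent norm, so Minkowski's inequality applies. We use the inclusion $L^{3,\infty}\cdot L^{3,\infty}\subset L^{3/2,\infty}$, the boundedness of the Fourier transform from $L^{3/2,\infty}$ to $L^{3,\infty}$, and the inequality $\|f\|_2\le C\|f\|_{3/2,\infty}^{3/4}\|f\|_\infty^{1/4}$.

## 2. Reformulation and boundary conditions

### 2.1. The collision operator

Write $L=\nu-K$, with $\nu=\nu[M]$ and $Kf=2Q^+(M,f)-M\nu[f]$. We use the following classical facts [6, Chapter 3]. The operator $K$ is compact and self-adjoint on $H$, the kernel of $L$ is $\mathcal N$, and $L$ commutes with orthogonal transformations of $\xi$. Moreover,
$$c\langle v\rangle\le\nu\le C\langle v\rangle,\qquad\langle Lf,f\rangle\ge c\|(I-\mathbf P)f\|_H^2 . \tag{2.1}$$
The constants are uniform in $U$, because $L$ is a translate of the operator at $U=0$.

Let $\bar Kf=2Q^+(M,f)+M\nu[f]$, and let $\mathbf k$ and $\bar{\mathbf k}\ge|\mathbf k|$ be the integral kernels of $K$ and $\bar K$.

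**Lemma 2.1.** *We have*
$$Q^+(\omega,\omega)\le C\nu\omega_0,\qquad\nu[\omega]\le C\nu,\qquad\bar K\omega\le C\langle v\rangle^{1/2}\omega_0 . \tag{2.2}$$
*For each $\varepsilon>0$ there is a cutoff $0\le\chi_\varepsilon(v,u)\le1$, independent of $U$ and supported in $|v|,|u|\le R_\varepsilon$, such that $\bar{\mathbf k}\chi_\varepsilon\le C_\varepsilon$ and the operator $\bar K'_\varepsilon$ with kernel $\bar{\mathbf k}(1-\chi_\varepsilon)$ satisfies*
$$\bar K'_\varepsilon\omega\le\varepsilon\nu\omega,\qquad\|\bar K'_\varepsilon\|_{H\to H}\le\varepsilon . \tag{2.3}$$

The proof is in Section 6. Let $K_\varepsilon$ have kernel $\mathbf k\chi_\varepsilon$, let $K_\varepsilon'=K-K_\varepsilon$, and define
$$AS(x,v)=\int_0^\infty e^{-\nu s}S(x-s\bar v,v)\,ds .$$
Let $E$ be $L^p$, $L^{p,\infty}$, or a sum of such spaces. Minkowski's inequality gives
$$\|AS\|_{X(E)}\le\|\nu^{-1}S\|_{X(E)},\qquad\|AK'_\varepsilon f\|_{X(E)}\le\varepsilon\|f\|_{X(E)}, \tag{2.4}$$
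$$\|\nu^{-1}Q(f,g)\|_{X^\infty}\le C\|f\|_{X^\infty}\|g\|_{X^\infty},\qquad\|\nu^{-1}Q(f,g)\|_{X^{3/2,\infty}}\le C\|f\|_{X^{3,\infty}}\|g\|_{X^{3,\infty}} . \tag{2.5}$$

### 2.2. Transport outside the obstacle

By the area formula, almost every line meets $\partial\mathcal O$ in finitely many points and crosses it transversally at each of them. We call the resulting pieces of the line *chords*. For fixed $v$, the flux measure on lines of direction $\bar v$ is $|v\cdot\vec n|\,dS$. In particular, both $R_x$ and the passage from one end of a chord to the other preserve $|v\cdot\vec n|\,dS\,dv$. Green's formula follows by integrating along chords.

Let $t_b(x,v)\in(0,\infty]$ be the backward exit time from $\Omega$, and let $x_b=x-t_b\bar v$. Fix $\kappa>0$ with $\kappa|v|\le\nu/2$.

**Lemma 2.2.** *Let $\nu/2\le\tilde\nu(x,v)\le2\nu$, and let $\omega_*$ be $\omega$ or $\omega_0$. If $|S|\le\nu\omega_*$ and $|r|\le\omega_*$, then the problem*
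$$v\cdot\nabla_xh+\tilde\nu h=S\ \text{ in }\Omega,\qquad h|_{\gamma_-}=\mathcal Bh+r$$
*has a unique solution with $h/\omega$ bounded. The solution is nondecreasing in $(S,r)$, and*
$$|h(x,v)|\le\int_0^{t_b}e^{-\nu s/2}|S|(x-s\bar v,v)\,ds+Ce^{-\kappa|x|}\omega_*(v). \tag{2.6}$$

*Proof.* We divide the proof into two steps.

*Step 1. Reduction to the boundary.* Subtracting the solution with zero inflow, we may assume $S=0$; this changes $r$ by a term bounded by $C\omega_*$. Then $h=0$ where $t_b=\infty$. Elsewhere,
$$h=\exp\Big(-\int_0^{t_b}\tilde\nu\,ds\Big)\varphi(x_b,v),\qquad\varphi=h|_{\gamma_-}.$$
Since $t_b|\bar v|\ge|x|-R_0$, it suffices to bound $\varphi$. Let $\mathcal G\varphi=h|_{\gamma_+}$. We must solve $\varphi=\mathcal B\mathcal G\varphi+r$. If $\mathcal O$ is convex, then $\mathcal G=0$ and we are done.

*Step 2. The case $\alpha\ge\alpha_0>0$.* Let $\mathcal B_s$ be the specular part of $\mathcal B$. In the norm $\|\varphi/\omega_*\|_\infty$ we have $\|\mathcal B_s\mathcal G\|\le1-\alpha_0$. Hence $W=(I-\mathcal B_s\mathcal G)^{-1}$ is bounded and positive. Put $M_w=\sqrt{2\pi}M_0$ and $J[f]=\int_{v\cdot\vec n<0}f|v\cdot\vec n|\,dv$. The equation becomes
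$$\varphi=W(\alpha M_wj+r),\qquad j=J[\mathcal GW(\alpha M_wj)]+J[\mathcal GWr].$$
From $\mathcal B_s\mathcal GM_w+\alpha M_w\le M_w$ we get $W(\alpha M_w)\le M_w$. The operator acting on $j\in L^\infty(\partial\mathcal O)$ therefore has norm at most $\operatorname{ess\,sup}J[e^{-\nu t_b/2}M_w]$.

Because the boundary is Lipschitz, at almost every boundary point there is a sector of directions, of fixed aperture, in which $t_b|\bar v|\ge c$ and $v\cdot\vec n\le-c|\bar v|$. Since $J[M_w]=1$, the norm is at most $1-c$. A second Neumann series gives $j$, and all the operators involved are positive. $\square$

For $S=0$ and $\tilde\nu=\nu$, we write $h=\mathcal Er$ and extend $h$ by zero to $\mathcal O$. Each operator in the two Neumann series preserves bounded almost everywhere convergence. Hence so does $\mathcal E$.

### 2.3. Reformulation in the whole plane

Let $Z$ be the space with norm $\|z\|_Z=\|e^{\kappa|x|}z\|_{X^\infty}$. For $\phi$ continuous along almost every line, define
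$$\mathcal C\phi=\mathcal E\,r[\phi]-\mathbf 1_{\mathcal O}\phi,\qquad\text{so that}\qquad\|\mathcal C\phi\|_Z\le C\|\mathbf 1_{B_{R_0}}\phi\|_{X^\infty}. \tag{2.7}$$

Given $g\in X^\infty$, put $z=g-AKg$. Then $g$ solves (1.6) exactly when $z=-AKg$ in $\mathcal O$ and $z$ solves $v\cdot\nabla_xz+\nu z=0$ in $\Omega$ with boundary datum $r+r[AKg]$. By Lemma 2.2, problem (1.6) is equivalent to
$$g=AKg+z,\qquad z=\mathcal C(AKg)+\mathcal Er . \tag{2.8}$$
In particular, $z\in Z$. In the sense of distributions on the whole plane,
$$(v\cdot\nabla_x+\nu)z=(v\cdot\nabla_x+L)g=(v\cdot\vec n)\,g\,dS,\qquad\text{hence}\qquad\int_{\mathbb R^2}\nu z\,dx=\int_{\partial\mathcal O}(v\cdot\vec n)\,g\,dS . \tag{2.9}$$

## 3. Estimates on the linear problem in the whole plane

### 3.1. The resolvent

For $k\in\mathbb R^2\setminus\{0\}$, put
$$B(k)=ik\cdot v+L,\qquad A_k=(ik\cdot v+\nu)^{-1},\qquad m(k)=(|k|^2+U|k_1|)^{-1},\qquad\theta=k/|k| .$$
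On $\mathcal N$, the operator $\mathbf P(\theta\cdot\xi)\mathbf P$ has the simple eigenvalues $\pm\sqrt{5/3}$ and a kernel with orthonormal basis
$$\chi_1=(\theta^\perp\cdot\xi)M,\qquad\chi_2=\xi_3M,\qquad\chi_3=10^{-1/2}(|\xi|^2-5)M .$$
Let $\psi_j=L^{-1}\big((\theta\cdot\xi)\chi_j\big)\in\mathcal N^\perp$. Then $\nu\psi_j\in H$. By parity in $\theta^\perp\cdot\xi$ and $\xi_3$,
$$\langle(\theta\cdot\xi)\psi_j,\chi_i\rangle=\eta_j\delta_{ij},$$
where $\eta_1=\eta_2=\eta$ and $\eta_3>0$ are constants. Define
$$\mathsf O(k)G=\sum_{j=1}^3\frac{\langle G,\chi_j\rangle}{iUk_1+\eta_j|k|^2}\,\chi_j .$$
The next lemma is a resolvent form of the spectral analysis of Ellis and Pinsky [3]. We give a direct proof, using a compensating test function in the spirit of Kawashima [11].

**Lemma 3.1.** *The operator $B(k)$ is invertible for $k\ne0$, and*
$$\|B(k)^{-1}G\|_H\le C\|G\|_H\qquad(|k|\ge1), \tag{3.1}$$
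$$\|B(k)^{-1}G\|_H\le Cm(k)\big(\|\mathbf PG\|_H+|k|\,\|G\|_H\big)\qquad(|k|\le1), \tag{3.2}$$
$$\|B(k)^{-1}G-\mathsf O(k)G\|_H\le C|k|^{-1}\|G\|_H\qquad(|k|\le1). \tag{3.3}$$

*Proof.* *Step 1. Two energy estimates.* Let $B(k)f=G$, and put $p=\|\mathbf Pf\|_H$ and $q=\|(I-\mathbf P)f\|_H$. Testing with $f$ and using (2.1),
$$q^2\le C(\|\mathbf PG\|_H\,p+\|G\|_H\,q).$$
Next we test with $(\theta\cdot v)\mathbf Pf$ and move $L$ onto the test function. The norm of this function is at least $cp$, since multiplication by $\theta\cdot v$ is injective on the finite-dimensional space $\mathcal N$, uniformly in $\theta$ and $U$. Hence
$$|k|p\le C(1+|k|)q+C\|G\|_H .$$
These two inequalities give (3.1), and they show that $B(k)$ is injective. Since $B(k)=A_k^{-1}(I-A_kK)$ with $A_kK$ compact, $B(k)$ is invertible.

*Step 2. Low frequencies.* Let $|k|\le1$ and $\mathfrak g=\|G\|_H+|k|^{-1}\|\mathbf PG\|_H$. Step 1 gives $q^2\le C\mathfrak g(q+\mathfrak g)$, so $q+|k|p\le C\mathfrak g$. Projecting the equation onto $\mathcal N$,
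$$i\mathbf P(k\cdot v)\mathbf Pf=\mathbf PG-i\mathbf P(k\cdot v)(I-\mathbf P)f .$$
The eigenvalues of $\mathbf P(k\cdot v)\mathbf P$ are $Uk_1$ and $Uk_1\pm\sqrt{5/3}\,|k|$. All of them have modulus at least $U|k_1|$. Hence $U|k_1|p\le C|k|\mathfrak g$, and so $p\le Cm|k|\mathfrak g$. Since $m|k|\ge c$, the same bound holds for $q$. This proves (3.2).

*Step 3. The expansion.* Suppose first that $G$ is orthogonal to all $\chi_j$. The operator $\mathbf P(\theta\cdot v)\mathbf P$ is uniformly invertible on the orthogonal complement of the $\chi_j$ in $\mathcal N$. Choose $h\in\mathcal N$ with $\mathbf P(\theta\cdot v)h=\mathbf PG$ and $\|h\|_H\le C\|G\|_H$. Then
$$B(k)^{-1}G=\frac{h}{i|k|}+B(k)^{-1}\big(G-(\theta\cdot v)h\big).$$
The last argument lies in $\mathcal N^\perp$. Thus (3.2) and $m|k|\le|k|^{-1}$ give (3.3) for such $G$.

Next, a direct computation gives
$$B(k)(\chi_j-i|k|\psi_j)=iUk_1\chi_j+|k|^2(\theta\cdot v)\psi_j=(iUk_1+\eta_j|k|^2)\chi_j+|k|^2G_j ,$$
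where $\|G_j\|_H\le C$ and $G_j$ is orthogonal to all $\chi_i$. Apply $B(k)^{-1}$, divide by $iUk_1+\eta_j|k|^2$, and use the first case for $G_j$. This gives (3.3) for $G=\chi_j$. $\square$

On the unit disk we have
$$\|m\|_{3/2,\infty}\le CU^{-2/3},\qquad\||k|m\|_{3,\infty}\le CU^{-1/3},\qquad\||k|m\|_2^2\le\|m\|_1\le C\ell . \tag{3.4}$$
Indeed, write $k=\rho(\cos\vartheta,\sin\vartheta)$. The set $\{m>t\}$ lies in $\{\rho<t^{-1/2},\ |\cos\vartheta|<(Ut\rho)^{-1}\}$, which has measure at most $CU^{-1}t^{-3/2}$. The set $\{|k|m>t\}$ lies in $\{\rho<t^{-1},\ |\cos\vartheta|<(Ut)^{-1}\}$, which has measure at most $CU^{-1}t^{-3}$. Finally, $\|m\|_1=\int_0^{2\pi}\log\big(1+(U|\cos\vartheta|)^{-1}\big)d\vartheta$.

Similarly,
$$\int_0^1\frac{d\rho}{iU\cos\vartheta+\eta_j\rho}=\frac{\ell}{\eta_j}+O\big(1+|\log|\cos\vartheta||\big).$$
Integrating in $\vartheta$, we obtain
$$\frac1{4\pi^2}\int_{|k|\le1}\mathsf O(k)\,dk=\ell\Lambda+O(1). \tag{3.5}$$
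Here $\Lambda$ multiplies $\xi_1M$ and $\xi_2M$ by $1/(4\pi\eta)$, $\chi_2$ by $1/(2\pi\eta)$, and $\chi_3$ by $1/(2\pi\eta_3)$. It vanishes on the orthogonal complement of these four functions. Note that $\|\mathsf O(k)G\|_H\le Cm(k)\|\Lambda G\|_H$.

### 3.2. The $L^2$–$L^\infty$ estimate

**Lemma 3.2.** *Let $\varpi(x)=1$ or $\varpi(x)=\log(e+|x|)$. If $f\in X^\infty$ and $f=AKf+z$, then*
$$\|f/\varpi\|_{X^\infty}\le C\|z\|_{X^\infty}+C\sup_y\varpi(y)^{-1}\|f\|_{L^2(B(y,1);H)} .$$

*Proof.* Call the left-hand side $N$ and the last supremum $N_2$. Put $\varrho(x)=\|f(x,\cdot)\|_H$, so that $\varrho\le CN\varpi$. Lemma 2.1 and the inequality $\varpi(x+y)\le(1+|y|)\varpi(x)$ give
$$|f(x,v)|\le\big(\|z\|_{X^\infty}+C\varepsilon N\varpi(x)\big)\omega(v)+C_\varepsilon\mathbf 1_{|v|\le R_\varepsilon}\int_0^\infty e^{-cs}\varrho(x-s\bar v)\,ds . \tag{3.6}$$
Fixing a small $\varepsilon$, we get $N\le C\|z\|_{X^\infty}+C_1\|\varrho/\varpi\|_\infty$.

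Now use (3.6) with another value of $\varepsilon$, and take the norm in $H$. For $s\le1$, the norm of $\varrho(x-s\bar v)$ in $L^2(|v|\le R_\varepsilon)$ is at most $C_\varepsilon N\varpi(x)$. For every $s>0$, the change of variables $y=x-s\bar v$ bounds it by $C_\varepsilon s^{-1}(1+s)^2N_2\varpi(x)$. Splitting the integral at $s_0\le1$,
$$\|\varrho/\varpi\|_\infty\le C\|z\|_{X^\infty}+(C\varepsilon+C_\varepsilon s_0)N+C_{\varepsilon,s_0}N_2 .$$
Choose $\varepsilon$ and then $s_0$ so that $C_1(C\varepsilon+C_\varepsilon s_0)\le\frac12$. $\square$

**Proposition 3.3.** *Let $z\in X^2\cap X^\infty$, and put*
$$\Sigma(k)=(ik\cdot v+\nu)\hat z(k),\qquad\beta(k)=\mathbf 1_{|k|\le1}\|B(k)^{-1}\Sigma(k)\|_H .$$
*If $\beta\in L^{3/2,\infty}$, then $g=AKg+z$ has a unique solution $g=\mathcal Rz$ in $X^\infty\cap X^{3,\infty}$. It satisfies $\hat g=B(k)^{-1}\Sigma$ and*
$$\begin{aligned}\|g\|_{X^\infty}&\le C(\|\beta\|_1+\|z\|_{X^2}+\|z\|_{X^\infty}),\\ \|g\|_{X^{3,\infty}}&\le C(\|\beta\|_{3/2,\infty}+\|z\|_{X^2}+\|z\|_{X^\infty}),\\ \|\hat g\|_{L^2(|k|>1;H)}&\le C\|z\|_{X^2}.\end{aligned} \tag{3.7}$$

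*Proof.* *Step 1. Construction.* Define $\hat g=B(k)^{-1}\Sigma=\hat z+B(k)^{-1}K\hat z$. The third bound follows from (3.1). Since $\|\beta\|_1\le C\|\beta\|_{3/2,\infty}$, we have $g\in L^\infty(H)+L^2(H)$.

Fix $\varepsilon\le\frac12$ so small that $\|A_kK'_\varepsilon\|_{H\to H}\le\frac12$. For each $v$, the Fourier transform of $K_\varepsilon g(\cdot,v)$ is bounded by $C\mathbf 1_{|v|\le R_\varepsilon}\|\hat g\|_H$. Therefore $K_\varepsilon g(\cdot,v)=u_1+u_2$, where
$$\|u_1\|_\infty\le C\|\beta\|_1,\qquad\|u_1\|_{3,\infty}\le C\|\beta\|_{3/2,\infty},\qquad\|u_2\|_2\le C\|z\|_{X^2}.$$
Summing the Neumann series for each $k$, we find
$$g=\sum_{j\ge0}(AK'_\varepsilon)^j(AK_\varepsilon g+z). \tag{3.8}$$
By (2.4), this series also converges in $X(L^2+L^\infty)$.

*Step 2. Bounds.* The mollifications of $g$ in $x$ belong to $X^\infty$ and solve the equation with mollified $z$. Lemma 3.2 with $\varpi=1$ then gives the first bound in (3.7). Consequently $u_2=K_\varepsilon g-u_1$ is bounded, and so it belongs to $L^3$. Summing (3.8) in $X^{3,\infty}$ gives the second bound.

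*Step 3. Uniqueness.* Suppose $g=AKg$ with $g\in X^\infty\cap X^{3,\infty}$. Then $g\in X^4\subset L^4(\mathbb R^2;H)$, and $(I-A_kK)\hat g=0$ in the sense of $H$-valued distributions. The operator $I-A_kK$ is smooth in $k$ and invertible for $k\neq0$. Hence $\hat g$ is supported at the origin. Thus $g$ is a polynomial in $x$ that belongs to $L^4$, and so $g=0$. $\square$

### 3.3. Quadratic sources and localized sources

Define
$$[\![g]\!]=U^{-1}\|g\|_{X^\infty}+U^{-1/3}\ell\,\|g\|_{X^{3,\infty}},\qquad Q_s(f,g)=\tfrac12\big(Q(f,g)+Q(g,f)\big).$$

**Lemma 3.4.** *The function $\phi=\mathcal RAQ_s(f,g)$ solves $v\cdot\nabla_x\phi+L\phi=Q_s(f,g)$ in the whole plane, and*
$$[\![\phi]\!]\le C\ell^{-1}[\![f]\!]\,[\![g]\!].$$

*Proof.* Normalize $[\![f]\!]=[\![g]\!]=1$, and put $S=Q_s(f,g)$. By (2.5) and interpolation,
$$\|\nu^{-1}S\|_{X^{3/2,\infty}}\le CU^{2/3}\ell^{-2},\qquad\|\nu^{-1}S\|_{X^\infty}\le CU^2,\qquad\|\nu^{-1}S\|_{X^2}\le CU\ell^{-3/2}.$$
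Let $b(k)=\|\hat S(k)\|_H$. Applying Minkowski's inequality to $b^2$, we get $\|b\|_{3,\infty}\le CU^{2/3}\ell^{-2}$ and $\|b\|_2\le CU\ell^{-3/2}$.

For $z=AS$ we have $\Sigma=\hat S$, and $\mathbf P\hat S=0$ by the conservation laws. Hence $\beta\le C|k|m\,b$ by (3.2). By (3.4),
$$\|\beta\|_1\le CU\ell^{-1},\qquad\|\beta\|_{3/2,\infty}\le CU^{1/3}\ell^{-2}.$$
The claim follows from (3.7). $\square$

**Lemma 3.5.** *Let $z\in Z$ and $G=\int\nu z\,dx$. Then $g=\mathcal Rz$ is defined, and*
$$\|\hat g(k)-\mathsf O(k)G\|_H\le C|k|^{-1}\|z\|_Z\qquad(|k|\le1), \tag{3.9}$$
$$\|g\|_{X^\infty}\le C(\ell\|\Lambda G\|_H+\|z\|_Z),\qquad\|g\|_{X^{3,\infty}}\le C(U^{-2/3}\|\Lambda G\|_H+\|z\|_Z), \tag{3.10}$$
$$|g(x,v)-\ell\,\Lambda G(v)|\le C\|z\|_Z\log(e+|x|)\,\omega(v). \tag{3.11}$$

*Proof.* Since $z$ decays exponentially, $\|\Sigma(k)-G\|_H\le C|k|\,\|z\|_Z$. Thus (3.9) follows from (3.2) and (3.3). It gives $\beta\le Cm\|\Lambda G\|_H+C|k|^{-1}\|z\|_Z$, and (3.10) follows from (3.4) and (3.7).

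Let $g^{\rm lo}$ be the part of $g$ with frequencies $|k|\le1$. By (3.9) and (3.5),
$$\|g^{\rm lo}(x)-\ell\Lambda G\|_H\le C\|z\|_Z\Big(1+\int_{|k|\le1}\frac{|e^{ik\cdot x}-1|}{|k|^2}\,dk\Big)\le C\|z\|_Z\log(e+|x|).$$
By (3.7), the rest of $g$ has norm at most $C\|z\|_Z$ in $L^2(H)$. Since $\Lambda G\in\mathcal N$ is independent of $x$, the function $f=g-\ell\Lambda G$ also solves $f=AKf+z$. Lemma 3.2 with $\varpi=\log(e+|x|)$ gives (3.11). $\square$

## 4. Existence for the linear exterior problem

### 4.1. Compactness

We call a sequence $f_n$ *regular* if it is bounded in $X^\infty$ and $|v\cdot\nabla_xf_n|\le C\nu\omega$ on almost every chord, both inside and outside $\mathcal O$.

The averaging lemma [7] states that, if $f_n$ and $v\cdot\nabla_xf_n$ are bounded in $L^2_{\rm loc}(D\times\mathbb R^3)$ for an open set $D$, then $\int f_n\psi\,dv$ is precompact in $L^2_{\rm loc}(D)$ for each $\psi\in C_c(\mathbb R^3)$. Take $D=\mathbb R^2\setminus\partial\mathcal O$ and use the uniform bound. It follows that every regular sequence has a subsequence along which
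$$\int f_n\psi\,dv\ \text{ converges in }L^1_{\rm loc}(\mathbb R^2)\ \text{ for every }\psi\text{ with }\psi\omega\in L^1 . \tag{4.1}$$

**Lemma 4.1.** *If $f_n$ is regular and $f_n\to0$ in $L^1_{\rm loc}(\mathbb R^2\times\mathbb R^3)$, then $\|\mathcal C(AKf_n)\|_Z\to0$. Here $U\in(0,\frac12]$ may depend on $n$.*

*Proof.* *Step 1. Integrals over segments.* Fix $R$. Let $\Gamma\subset B_R$ be a segment with unit normal $e$ that meets $\partial\mathcal O$ in finitely many points. We claim that
$$\sup_\Gamma\int_\Gamma\int_{|u|\le R}|f_n(y,u)|\,du\,dy\to0 . \tag{4.2}$$
The integral of $\omega$ over $\{|u\cdot e|\le\delta\}$ tends to zero with $\delta$, uniformly in $e$. So it suffices to prove (4.2) with the extra factor $|u\cdot e|$.

Let $0<\tau\le1$. Call a chord *short* if the velocity $u$ traverses it in time less than $2\tau$. Each transversal line meets $\Gamma$ at most once. Hence the lines that contain a short chord contribute at most
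$$\epsilon(\tau)=C\int_\gamma\mathbf 1_{\{\text{a short chord starts at }(x,u)\}}\,\omega(u)|u\cdot\vec n|\,dS\,du .$$
This quantity is independent of $\Gamma$ and $n$, and it tends to zero with $\tau$ by dominated convergence.

On every other line, one can move from $y$ for time $\tau$, either forward or backward, without leaving the chord. Therefore
$$|f_n(y,u)|\le\frac1\tau\int_{-\tau}^\tau|f_n(y+s\bar u,u)|\,ds+C\tau\nu\omega .$$
The map $(y,s)\mapsto y+s\bar u$ has Jacobian $|u\cdot e|$. Thus
$$\int_\Gamma\int_{|u|\le R}|f_n|\,|u\cdot e|\,du\,dy\le\epsilon(\tau)+C_R\tau+\tau^{-1}\|f_n\|_{L^1(B_{2R}\times\{|u|\le R\})}.$$
Letting $n\to\infty$ and then $\tau\to0$ proves (4.2).

*Step 2. Conclusion.* By (2.2), $|AKf_n|\le C\omega_0\le C|\bar v|^{1/4}\omega$. This handles $|\bar v|\le\varepsilon$. By (2.4), $|AK'_\varepsilon f_n|\le C\varepsilon\omega$. Finally, for $x\in B_{R_0}$, $|\bar v|\ge\varepsilon$ and $T>0$,
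$$|AK_\varepsilon f_n(x,v)|\le C_\varepsilon\mathbf 1_{|v|\le R_\varepsilon}\Big(e^{-cT}+\frac1\varepsilon\int_{[x-T\bar v,\,x]}\int_{|u|\le R_\varepsilon}|f_n|\,du\,dy\Big).$$
Let $n\to\infty$, then $T\to\infty$, then $\varepsilon\to0$. We obtain $\|\mathbf 1_{B_{R_0}}AKf_n\|_{X^\infty}\to0$, and (2.7) completes the proof. $\square$

### 4.2. The a priori estimate

**Lemma 4.2.** *There is $U_0>0$ such that, for $U\le U_0$ and admissible $r$, every solution $g\in X^\infty\cap X^{3,\infty}$ of (1.6) satisfies (1.7).*

*Proof.* Let $z$ be as in (2.8), and let $G=\int\nu z\,dx$. By Proposition 3.3, $g=\mathcal Rz$. We divide the proof into four steps.

*Step 1. The logarithmic gain.* Since $g=0$ in $\mathcal O$, (3.11) gives
$$\ell\,\|\Lambda G\|_H\le C\|z\|_Z .$$
By (2.9), $\mathbf D[g]=-\int\bar\xi G\,dv-Ue_1\int G\,dv$. Together with (3.10), this yields
$$\|g\|_{X^\infty}+U^{2/3}\ell\,\|g\|_{X^{3,\infty}}+\ell\,|\mathbf D[g]|\le C\|z\|_Z . \tag{4.3}$$
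It remains to prove $\|z\|_Z\le C|r|_\gamma$.

*Step 2. The energy estimate.* Multiply (1.6) by $g/M$ and by a cutoff at $|x|\sim R$. The term containing the gradient of the cutoff is at most
$$CR^{-1}\|\mathbf 1_{B_{2R}}g\|^2_{X^2}\le CR^{-1/3}\|g\|^2_{X^{3,\infty}},$$
which tends to zero as $R\to\infty$. Hence
$$2\int_\Omega\langle Lg,g\rangle\,dx=\int_\gamma(v\cdot\vec n)\frac{g^2}{M_0}\,dS\,dv+\int_\gamma(v\cdot\vec n)\,g^2\Big(\frac1M-\frac1{M_0}\Big)dS\,dv .$$
By Jensen's inequality, $\mathcal B$ is a contraction from $\gamma_+$ to $\gamma_-$ in $L^2(|v\cdot\vec n|M_0^{-1}dS\,dv)$. The first integral on the right is therefore at most $C|r|_\gamma(\|g\|_{X^\infty}+|r|_\gamma)$.

In the second integral we use $|M^{-1}-M_0^{-1}|\le CU\langle v\rangle e^{|v|}M_0^{-1}$ and $|g|\le\|g\|_{X^\infty}\omega$. We obtain
$$\|(I-\mathbf P)g\|^2_{L^2(H)}\le CU\|g\|^2_{X^\infty}+C|r|_\gamma(\|g\|_{X^\infty}+|r|_\gamma). \tag{4.4}$$

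*Step 3. The limit $U\to0$.* Suppose the lemma is false. Then there are $U_n\to0$ and solutions $g_n$ with admissible data $r_n$, such that $\|z_n\|_Z=1$ and $|r_n|_\gamma\to0$. By (4.3), the sequence $g_n$ is regular. Along a subsequence, (4.1) holds, and $g_n$ and its boundary values converge weakly-$*$. Call the limit $g$.

By (4.4), $(I-\mathbf P)g_n\to0$ in $L^2(H)$, so $Lg_n\to0$ in distributions. Thus
$$g=(a+b\cdot v+d|v|^2)M_0,\qquad v\cdot\nabla_xg=0\ \text{ in }\Omega .$$
Comparing coefficients in $v$, we see that $a$, $d$ and $b_3$ are constant in $\Omega$, and that $(b_1,b_2)$ is a rigid motion. Since $g$ is bounded, this rigid motion is constant too. So $g=g_\infty(v)\mathbf 1_\Omega$.

Passing to the limit in (2.9) shows that the boundary values converge to $g_\infty$. Therefore $g_\infty=\mathcal Bg_\infty$ on $\gamma_-$. The net mass flux then vanishes, which gives $b\cdot\vec n=0$ almost everywhere on $\partial\mathcal O$. Hence $b_1=b_2=0$, and $g_\infty$ is invariant under $R_x$. If $\alpha>0$ on a set of positive measure, it follows that $g_\infty$ is a multiple of $M_0$.

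*Step 4. The limit vanishes.* Let $\psi\in\mathcal N$ be bounded in $H$, and suppose that
$$|\langle\mathsf O(k)G_n,\psi\rangle|\le CU_nm(k). \tag{4.5}$$
By (3.9) and (3.4), the Fourier transform of $\langle g_n,\psi\rangle$ is bounded in $L^{4/3}$ on the unit disk. By (3.7), it is bounded in $L^2$ outside the disk. Thus $\langle g_n,\psi\rangle$ is bounded in $L^4+L^2$. Its weak limit is constant in $\Omega$, so it must be zero.

The function $\psi=|\xi|^2M$ is orthogonal to every $\chi_j$, so it satisfies (4.5). This gives $\int|v|^2g_\infty\,dv=0$. Hence $g_\infty=0$ unless $\alpha=0$ almost everywhere.

In that remaining case, admissibility and (2.9) give $\int(1,v_3,|v|^2)G_n\,dv=0$. Then $\langle G_n,\chi_2\rangle=0$ and $\langle G_n,\chi_3\rangle=O(U_n)$, so (4.5) holds for $\chi_2$ and $\chi_3$. The moments of $g_\infty$ against $v_3$, $|v|^2$ and $|v|^2-5$ all vanish, and again $g_\infty=0$.

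By (4.1), $\mathbf Pg_n\to0$ in $L^1_{\rm loc}$. Together with (4.4), this gives $g_n\to0$ in $L^1_{\rm loc}$. Lemma 4.1 and (2.8) now yield $\|z_n\|_Z\to0$, a contradiction. $\square$

### 4.3. Existence of the solution

**Proof of Theorem 1.1.** Fix $U\le U_0$, and define the bounded operator $\mathcal Tz=\mathcal C(AK\mathcal Rz)$ on $Z$. By (2.8), problem (1.6) is equivalent to
$$(I-\mathcal T)z=\mathcal Er .$$
Lemma 4.2 with $r=0$ shows that $I-\mathcal T$ is injective. The Fredholm alternative holds for any operator that has a compact power. It therefore suffices to prove that $\mathcal T^3$ is compact.

Let $z_n$ be bounded in $Z$, and put $z_n^j=\mathcal T^jz_n$ and $g_n^j=\mathcal Rz_n^j=AKg_n^j+z_n^j$. For $j\ge1$, the sequence $z_n^j$ is regular by the definition of $\mathcal C$, and hence so is $g_n^j$.

By (4.1), we may pass to a subsequence along which $Kg_n^1$ and $Kg_n^2$ converge almost everywhere. By dominated convergence along lines, $AKg_n^1$ and $AKg_n^2$ converge almost everywhere, both in the plane and on $\gamma$. Hence $z_n^2=\mathcal C(AKg_n^1)$ converges almost everywhere, and so does $g_n^2$.

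Lemma 4.1, applied to differences of the $g_n^2$, shows that $z_n^3=\mathcal C(AKg_n^2)$ is a Cauchy sequence in $Z$. This proves compactness. The estimate (1.7) is Lemma 4.2. $\square$

## 5. Construction of the flow and remainder estimate

We begin with an observation. Suppose that $v\cdot\nabla_x\phi+L\phi=S$ in the whole plane, and let $\Psi$ be a collision invariant. Green's formula in $\mathcal O$ gives
$$\int_\gamma\Psi\,(v\cdot\vec n)\,\phi\,dS\,dv=\int_{\mathcal O}\int_{\mathbb R^3}\Psi S\,dv\,dx . \tag{5.1}$$
Specular reflection preserves $1$, $v_3$ and $|v|^2$. So $r[\phi]$ is admissible whenever the right-hand side of (5.1) vanishes for these three invariants. In particular, this holds for $\phi=M$ and for the functions $\phi$ of Lemma 3.4. These functions also satisfy $\mathbf D[\phi]=0$.

### 5.1. Construction of $F$

**Proposition 5.1.** *For small $U$, problem (1.5) has a solution $g$, extended by zero to $\mathcal O$, with $[\![g]\!]\le C$. It is the only solution with $[\![g]\!]\le c\ell$. The function $F=M+g$ is nonnegative and satisfies (1.8).*

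*Proof.* *Step 1. The fixed point.* Define
$$\mathcal Q(f,g)=\mathbf 1_\Omega\phi+\mathcal S\,r[\phi],\qquad\phi=\mathcal RAQ_s(f,g).$$
By the uniqueness in Theorem 1.1, a function $g\in X^\infty\cap X^{3,\infty}$ that vanishes in $\mathcal O$ solves (1.5) if and only if
$$g=\mathcal S\,r[M]+\mathcal Q(g,g).$$
For admissible $r$, (1.7) gives $[\![\mathcal Sr]\!]\le CU^{-1}|r|_\gamma$. Since $r[M_0]=0$ and $|M-M_0|\le CU\omega_0$, we have $|r[M]|\le CU\omega_0$. Combining these facts with Lemma 3.4,
$$[\![\mathcal S\,r[M]]\!]\le C,\qquad[\![\mathcal Q(f,g)]\!]\le C\ell^{-1}[\![f]\!]\,[\![g]\!].$$
For small $c$ and large $\ell$, the map is therefore a contraction of the ball $[\![g]\!]\le c\ell$. Its fixed point satisfies $[\![g]\!]\le C$.

*Step 2. Removal of the singular weight.* By (2.2), $|\nu[g]|\le CU\nu$. Hence $\tilde\nu=\nu[F]$ lies between $\nu/2$ and $2\nu$. We write (1.5) as
$$v\cdot\nabla_xg+\tilde\nu g=Kg+Q^+(g,g).$$
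By (2.2), the right-hand side is bounded by $CU\nu\omega_0$, and its norm in $L^{3,\infty}_x$ is at most $CU^{1/3}\ell^{-1}\nu\omega_0$. Applying (2.6) with $\omega_*=\omega_0$ gives (1.8).

*Step 3. Positivity.* Let $F_\pm$ be the positive and negative parts of $F$, and let $N=\|F_-\|_{X^\infty}$. Fix $\varepsilon>0$. By (1.8), if $U$ is small then $F>0$ for $|v|\le R_\varepsilon$. Thus $\bar KF_-=\bar K'_\varepsilon F_-$, and Lemma 2.1 gives
$$-Q^+(F,F)\le2Q^+(F_+,F_-)\le\bar KF_-+2Q^+(|g|,F_-)\le(\varepsilon+CU)N\nu\omega .$$
The function $F$ solves $v\cdot\nabla_xF+\tilde\nu F=Q^+(F,F)$ with $F|_{\gamma_-}=\mathcal BF$. The monotonicity in Lemma 2.2 and (2.6) give $N\le C(\varepsilon+U)N$. For small $\varepsilon$ and $U$, this forces $N=0$. $\square$

### 5.2. The remainder and the drag

We compare $g$ with the field of the point force $-\mathbf D_*$. Choose a smooth function $\zeta(x)$ with compact support in the interior of $\mathcal O$ and integral one. Set
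$$G_*=-\frac{4\pi\eta U}{\ell}\,v_1M_0,\qquad z_*=\frac{\zeta G_*}{\nu},\qquad g_*=\mathcal Rz_* .$$
Then $\|z_*\|_Z\le CU/\ell$ and $\int\nu z_*\,dx=G_*$. The function $g_*$ solves the homogeneous linear equation in $\Omega$. By (5.1), $r[g_*]$ is admissible and
$$\mathbf D[g_*]=-\int\bar v\,G_*\,dv=\mathbf D_* .$$

Since $\|v_1M_0-\xi_1M\|_H\le CU$, the definition of $\Lambda$ gives
$$\ell\,\Lambda G_*=-U\xi_1M+O(U^2\omega)=M_0-M+O(U^2\omega).$$
By Lemma 3.5, $[\![g_*]\!]\le C$ and
$$|M+g_*-M_0|\le\frac{CU}{\ell}\log(e+|x|)\,\omega . \tag{5.2}$$

**Proof of Theorem 1.3.** Existence, positivity and (1.8) follow from Proposition 5.1. So does uniqueness, after decreasing $c$, because $\omega_0\le\omega$.

Let $\phi=\mathcal RAQ(g,g)$, so that $[\![\phi]\!]\le C/\ell$. The remainder $g_R=g-\mathbf 1_\Omega(g_*+\phi)$ solves (1.6) with the admissible datum
$$r_R=r[M+g_*+\phi]=r[M+g_*-M_0]+r[\phi].$$
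By (5.2), $|r_R|_\gamma\le CU/\ell$. Theorem 1.1 therefore gives
$$[\![g-\mathbf 1_\Omega g_*]\!]\le\frac C\ell,\qquad|\mathbf D[g_R]|\le\frac{CU}{\ell^2}. \tag{5.3}$$
Since $\mathbf D[M]=\mathbf D[\phi]=0$, we have $\mathbf D[F]=\mathbf D_*+\mathbf D[g_R]$. This proves (1.9). The estimate (1.10) follows from (5.2) and (5.3).

It remains to prove (1.11). Put $j_*=\int\bar\xi g_*\,dv$. Since $\int\bar\xi G_*\,dv=-\mathbf D_*$, (3.9) gives
$$|\hat j_*(k)+\widehat{\mathsf E}_U(k)\mathbf D_*|\le\frac{CU}{\ell|k|}\qquad(|k|\le1).$$
The low-frequency part of $j_*+\mathsf E_U\mathbf D_*$ is therefore $O(U)$ in $L^{3,\infty}$.

By (3.7) and the bound $\|\hat j_*\|_{L^1(|k|\le1)}\le CU$, the high-frequency part of $j_*$ is $O(U)$ in $L^2\cap L^\infty$. The high-frequency part of $\mathsf E_U\mathbf D_*$ is $O(U)$ in $L^3$, because $|k|^{-2}\in L^{3/2}(|k|>1)$. Hence
$$\|j_*+\mathsf E_U\mathbf D_*\|_{3,\infty}\le CU .$$

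In $\Omega$ we now write
$$\int\bar vF\,dv-Ue_1+\mathsf E_U\mathbf D[F]=(j_*+\mathsf E_U\mathbf D_*)+\int\bar\xi\,(g-g_*)\,dv+Ue_1\int g\,dv+\mathsf E_U\mathbf D[g_R].$$
By (5.3) and $\|\mathsf E_U\|_{3,\infty}\le CU^{-2/3}$, each of the four terms has norm at most $CU^{1/3}\ell^{-2}$ in $L^{3,\infty}(\Omega)$. This proves (1.11). $\square$

## 6. Appendix: proof of Lemma 2.1

*Step 1. Proof of (2.2).* Fix $v,u$, and put $d\pi=|v-u|\,d\sigma/4\pi$ and $\rho=\langle v\rangle\langle u\rangle$. Then $|v-u|\le\rho$ and $\langle v'\rangle\le\rho$.

The point $v'$ is uniformly distributed on a sphere of diameter $|v-u|$. By Archimedes' theorem, the image of $d\pi$ under $\sigma\mapsto v_1'$ is Lebesgue measure on an interval $I$ of length $|v-u|$. Since $M/\omega_0\le Ce^{-|v|^2/16}$, we obtain
$$\int\lambda(v')^2d\pi\le\rho^{1/2}\int_I|s|^{-1/2}ds\le C\rho,\qquad\int\Big(\frac{M}{\omega_0}\Big)^2(v')\,d\pi\le C .$$
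The same bounds hold with $u'$ in place of $v'$. Using $\omega_0(v')\omega_0(u')=\omega_0(v)\omega_0(u)$ and the Cauchy–Schwarz inequality,
$$Q^+(\omega,\omega)\le C\omega_0(v)\int\rho\,\omega_0(u)\,du,\qquad Q^+(M,\omega)\le C\omega_0(v)\int\rho^{1/2}\omega_0(u)\,du .$$
Finally, $\nu[\omega]\le\langle v\rangle\int\langle u\rangle\omega\,du\le C\langle v\rangle$. These three bounds give (2.2).

*Step 2. Proof of (2.3).* We use the classical bounds on the hard-sphere kernel [6, Chapter 3]. First,
$$\bar{\mathbf k}(v,u)\le C(|v-u|^{-1}+\langle u\rangle).$$
Second, the kernel $\tilde{\mathbf k}=M(v)^{-1/2}\,\bar{\mathbf k}\,M(u)^{1/2}$ is symmetric and satisfies $\int\tilde{\mathbf k}\,du\le C\langle v\rangle^{-1}$.

Let $\chi^N$ be the indicator function of $\{|v|,|u|\le N,\ |v-u|\ge1/N\}$. Then $\bar{\mathbf k}\chi^N$ is bounded.

For $|v|\ge R$, (2.2) gives $\int\bar{\mathbf k}\,\omega\,du\le CR^{-1/2}\nu\omega$, and also $\int\tilde{\mathbf k}\,du\le C/R$. For $|v|\le R\le N$, the function $1-\chi^N(v,\cdot)$ is supported in $\{|u|>N\}\cup\{|v-u|<1/N\}$. By the Cauchy–Schwarz inequality, the integrals of $\bar{\mathbf k}(1-\chi^N)\omega$ and $\tilde{\mathbf k}(1-\chi^N)$ in $u$ tend to zero as $N\to\infty$, uniformly in $|v|\le R$ and in $U$.

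Choose $R$ and then $N$ large, and set $\chi_\varepsilon=\chi^N$. This gives the first bound in (2.3). The second follows from Schur's test. $\square$

## References

1. R. E. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, *Comm. Pure Appl. Math.* 33 (1980), 651–666.
2. C. Cercignani, Stokes paradox in kinetic theory, *Phys. Fluids* 11 (1968), 303–308.
3. R. S. Ellis and M. A. Pinsky, The first and second fluid approximations to the linearized Boltzmann equation, *J. Math. Pures Appl.* 54 (1975), 125–156.
4. R. Esposito, Y. Guo and R. Marra, Hydrodynamic limit of a kinetic gas flow past an obstacle, *Comm. Math. Phys.* 364 (2018), 765–823.
5. R. Finn and D. R. Smith, On the stationary solutions of the Navier–Stokes equations in two dimensions, *Arch. Rational Mech. Anal.* 25 (1967), 26–39.
6. R. T. Glassey, *The Cauchy Problem in Kinetic Theory*, SIAM, 1996.
7. F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, *J. Funct. Anal.* 76 (1988), 110–125.
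8. Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, *Arch. Ration. Mech. Anal.* 197 (2010), 713–809.
9. Y. Guo, J. Jang and N. Jiang, Acoustic limit for the Boltzmann equation in optimal scaling, *Comm. Pure Appl. Math.* 63 (2010), 337–361.
10. F. Huang, J. Ouyang and Y. Wang, Hilbert expansion of the Boltzmann equation on a 2-dimensional disk with specular boundary condition, arXiv preprint, April 2025.
11. S. Kawashima, The Boltzmann equation and thirteen moments, *Japan J. Appl. Math.* 7 (1990), 301–320.
12. H. Kozono and M. Yamazaki, Exterior problem for the stationary Navier–Stokes equations in the Lorentz space, *Math. Ann.* 310 (1998), 279–305.
13. H. Lamb, On the uniform motion of a sphere through a viscous fluid, *Philos. Mag.* 21 (1911), 112–121.
14. N. B. Maslova, Stationary solutions of the Boltzmann equation in unbounded domains, *Dokl. Akad. Nauk SSSR* 260 (1981), 844–848.
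15. N. B. Maslova, Stationary solutions of the linearized Boltzmann equation, *Trudy Mat. Inst. Steklov.* 159 (1983), 41–60.
16. S. Ukai and K. Asano, Steady solutions of the Boltzmann equation for a gas flow past an obstacle, I. Existence, *Arch. Rational Mech. Anal.* 84 (1983), 249–291.
17. S. Ukai and K. Asano, Steady solutions of the Boltzmann equation for a gas flow past an obstacle, II. Stability, *Publ. Res. Inst. Math. Sci.* 22 (1986), 1035–1062.
18. K. Yamamoto and K. Sera, Flow of a rarefied gas past a circular cylinder, *Phys. Fluids* 28 (1985), 1286–1293.
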